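\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\numberwithin{equation}{section}

\begin{document}

\title{{\bf Asymptotic Velocities and Singular Continuous Scattering for the Gravitational Hartree Equation}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every $H^1$-solution of the gravitational Hartree equation $i\partial_t u=-\frac12\Delta u-(|x|^{-1}\ast|u|^2)u$ on $\RR^3$ has an asymptotic velocity distribution: the measures $t^3|u(t,ty)|^2dy$ converge as $t\to\infty$. No smallness, symmetry or spatial decay is assumed. Solitary waves contribute atoms to the limit, and radiation contributes an absolutely continuous measure. We show that a third behavior occurs. There are Schwartz solutions of any mass for which the limit has no atoms, but gives any prescribed fraction in $(0,1)$ of the mass to a Cantor set of Hausdorff dimension zero. For these solutions even the weak form of soliton resolution fails, in which scattering is required only away from a discrete family of trajectories.
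\end{abstract}

\section{Introduction}

The subject of this paper is the behavior for large times of solutions to
\begin{equation}\label{eq-H}
i\partial_t u=-\tfrac12\Delta u-W[u]\,u,\qquad W[u]:=\frac1{|x|}\ast|u|^2,\qquad (t,x)\in\RR^{1+3}.
\end{equation}
This is the nonrelativistic limit of the boson star equation
\begin{equation}\label{eq-B}
i\partial_t u=\sqrt{1-\Delta}\,u-W[u]\,u,
\end{equation}
which Lenzmann \cite{L} showed to be globally well-posed below a critical mass. Equation \eqref{eq-H} is globally well-posed in $H^1$ for every mass. Its solutions conserve mass and energy, are bounded in $H^1$, and remain Schwartz functions if they are so initially; see \cite{GV,C}. In both cases, the question left by the well-posedness theory is what the global solutions eventually do.

Two kinds of behavior are well understood. Small localized solutions scatter after a logarithmic correction of the phase; see \cite{HN,PX} for \eqref{eq-H} and \cite{P} for \eqref{eq-B}. There are also solitary waves, and for \eqref{eq-H} there are sums of solitary waves that follow expanding Newtonian orbits \cite{KMR,W}. The soliton resolution conjecture predicts that solutions, at least generic ones, decompose into these two ingredients.

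For local nonlinearities, weaker statements are known or expected to hold for \emph{all} bounded solutions. Tao \cite{T} proved, in dimensions $d\ge5$, a decomposition into a free wave and finitely many compact pieces. Liu and Soffer \cite{LS} split radial solutions into a free wave and a part that spreads slowly. Hassell, Jia and Wu \cite{HJW} formulate a weak soliton resolution conjecture that leaves the behavior near finitely many velocities unspecified. We know of no published asymptotic description of arbitrary nonsymmetric solutions of \eqref{eq-H}.

A natural object for such a description is the velocity distribution
\begin{equation}\label{eq-mu}
d\mu_t(y):=t^3|u(t,ty)|^2\,dy .
\end{equation}
Theorem \ref{th-1} says that $\mu_t$ always has a limit $\mu$. Each of the resolution statements above, if valid for \eqref{eq-H}, would force $\mu$ to be the sum of an atomic and an absolutely continuous measure. Theorem \ref{th-2} says that $\mu$ can have a singular continuous part, even for Schwartz data. Thus a complete scattering theory for \eqref{eq-H} cannot consist of radiation and countably many clusters, whatever the internal dynamics of the clusters may be.

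Both proofs use the Galilei invariance of \eqref{eq-H}. We do not obtain the corresponding results for \eqref{eq-B}.

We briefly describe the methods and their origin. Theorem \ref{th-1} rests on a convex functional whose gradient is nearly constant on clusters. This is the idea of Graf \cite{G} and Derezi\'nski \cite{D} in linear $N$-body scattering. Their constructions run over the finitely many cluster decompositions, which are not available for a continuous density. We use instead a one-parameter maximization that selects a plane with little mass nearby.

For Theorem \ref{th-2}, we nest infinitely many copies of the ``Swiss cheese'' construction of Einstein and Straus \cite{ES}, using radial dust flows of Lema\^itre--Tolman--Bondi type. (Radial dust flows are used for WKB approximations of Schr\"odinger--Poisson systems in \cite{Ma}. Widely separated scales also underlie the linear examples of singular continuous spectrum in \cite{Pe}.) We correct the flow to all orders for the quantum pressure, and then solve backward from infinity, as in \cite{Me,KMR}. The main analytic point is Lemma \ref{lem-resp}, which shows that errors grow only polynomially. A direct use of Gronwall's inequality would lose a factor $\exp(Ct^{1/3})$.

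The remaining sections have the following content.
\begin{itemize}
\item Section \ref{sec-main} states Theorems \ref{th-1}--\ref{th-3}.
\item Section \ref{sec-proofs} contains their proofs.
\item Appendix \ref{sec-app} supplies the estimates for the radial dust flow and for higher norms.
\end{itemize}

\subsubsection*{Notation}
We write $\|\cdot\|_p$ for the norm of $L^p(\RR^3)$, $\langle f,g\rangle=\int\bar fg$, $\langle x\rangle=(1+|x|^2)^{1/2}$ and $D=-i\nabla$. The Fourier transform is unitary, and $\cS$ is the Schwartz space. Jacobian matrices are denoted by $\nabla X$, and time derivatives by a dot. The relation $a\lesssim b$ means $a\le Cb$, and $a\approx b$ means $a\lesssim b\lesssim a$. A quantity is $O(t^{-\infty})$ if it is $O(t^{-K})$ for every $K$. For $\cS$-valued functions this refers to every seminorm. Measures converge \emph{narrowly} if their integrals against all bounded continuous functions converge.

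We often use three consequences of the Hardy and Hardy--Littlewood--Sobolev inequalities:
\begin{equation}\label{eq-Coul}
\begin{gathered}
\big\||x|^{-1}\ast(fg)\big\|_\infty\le2\|f\|_2\|\nabla g\|_2,\qquad
\|\nabla W[f]\|_\infty\le4\|\nabla f\|_2^2,\\
\big\|\nabla|x|^{-1}\ast(fg)\big\|_3\lesssim\|f\|_2\|\nabla g\|_2 .
\end{gathered}
\end{equation}

\section{Main Results}\label{sec-main}

\subsection{Existence of Asymptotic Velocities}

\begin{theorem}\label{th-1}
Let $u\in C^0(\RR;H^1(\RR^3))$ solve \eqref{eq-H}. Then the measures $\mu_t$ in \eqref{eq-mu} converge narrowly, as $t\to\infty$, to a measure $\mu$ of total mass $\|u(0)\|_2^2$.
\end{theorem}

\begin{remarks}
1) Suppose that a continuous curve $x(t)$ carries mass at least $c>0$ within distance $o(t)$. Then $x(t)/t$ converges. Indeed, it is bounded, and its limit points form a connected set of atoms of $\mu$ of mass at least $c$. So every persistent lump has an asymptotic velocity, however often it interacts with the rest of the solution.

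2) If $\mu$ has no atoms, then the mass in balls of any fixed radius tends to zero uniformly. By \eqref{eq-Coul}, so does the potential energy. Hence $\mu$ has an atom whenever the energy is negative.

3) The proof uses only the $H^1$-bound and the fact that the kernel is even with gradient $O(|x|^{-2})$. It applies to all Coulomb and Yukawa kernels, of either sign, considered in \cite{L}.
\end{remarks}

\subsection{Singular Continuous Velocity Distributions}

\begin{theorem}\label{th-2}
Let $0<N_0<N$. There is a solution $u$ of \eqref{eq-H} with $u(0)\in\cS$ and $\|u(0)\|_2^2=N$ that has the following properties.
\begin{enumerate}
\item[i)] $\|u(t)\|_\infty\lesssim t^{-1}$ for $t\ge1$.
\item[ii)] The limit $\mu$ has no atoms. There is a compact set $Z\subset\RR^3$ of Hausdorff dimension zero such that $\mu(Z)=N_0$ and $\mu$ is absolutely continuous on $\RR^3\setminus Z$.
\item[iii)] $\|\chi(D)u(t)-\chi(x/t)u(t)\|_2\to0$ as $t\to\infty$, for all $\chi\in C_0^\infty(\RR^3)$. In particular, $\mu$ is also the limit of the momentum distributions $|\hat u(t,\xi)|^2d\xi$.
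\end{enumerate}
\end{theorem}

\begin{remarks}
1) The scaling $u\mapsto\kappa^2u(\kappa^2t,\kappa x)$ with $\kappa\to0$ gives such solutions with arbitrarily small initial data in any fixed $H^s$, $s\ge0$. They are not small in the weighted norms of \cite{HN,P}.

2) The mass on $Z$ breaks up into more and more expanding balls. Each ball is almost marginally bound for a long time before it breaks up again.
\end{remarks}

\subsection{Failure of Weak Soliton Resolution}

By a \emph{modified free wave} we mean a function of one of the forms
\[
f(t)=e^{i\Theta(t,D)}g\qquad\mbox{or}\qquad f(t)=e^{i\Theta(t,x)}e^{it\Delta/2}g,
\]
where $g\in L^2$ and $\Theta$ is an arbitrary real measurable function.

\begin{theorem}\label{th-3}
Let $u$ be as in Theorem \ref{th-2}, and let $f$ be any modified free wave. Let $x_1(t),\dots,x_n(t)$ be arbitrary points of $\RR^3$, let $R(t)=o(t)$, and put $\Omega(t)=\{x:|x-x_j(t)|>R(t)\mbox{ for all }j\}$. Then
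\[
\liminf_{t\to\infty}\int_{\Omega(t)}|u(t,x)-f(t,x)|^2\,dx\ \ge\ N_0 .
\]
\end{theorem}

\begin{remark}
The lower bound does not depend on $n$. It therefore also excludes an infinite series of solitary waves that converges in $L^2$ uniformly in time. We make no claim about generic data.
\end{remark}

\section{Proof of the Main Results}\label{sec-proofs}

\subsection{Proof of Theorem \ref{th-1} (Existence of Asymptotic Velocities)}

Put $\rho=|u|^2$, $j=\im(\bar u\,\partial_1u)$ and $N=\|u\|_2^2$. Constants may depend on $N$ and on $\sup_t\|\nabla u(t)\|_2$.

\subsubsection*{Step 1: A Virial Identity}

For $\varphi=\varphi(t,x_1)$ such that $\varphi-(x_1)_+$ is bounded in $x_1$, define
\[
I[\varphi](t):=\int\big(\varphi-(x_1)_+\big)\rho\,dx+\int_0^t\!\!\int_{x_1>0}j\,dx\,ds .
\]
If $\rho(0)$ has a first moment, this is $\int\varphi\rho$ up to a constant. For the smooth $\varphi$ used below, the local conservation laws of mass and momentum give $\dot I=\int(\varphi_t\rho+\varphi_1j)$ and
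\begin{equation}\label{eq-vir}
\ddot I=\int\Big(\varphi_{tt}\rho+2\varphi_{t1}j+\varphi_{11}|\partial_1u|^2-\tfrac14\varphi_{1111}\rho+\varphi_1\rho\,\partial_1W[u]\Big)dx,
\end{equation}
where subscripts denote derivatives. As usual, this is checked for $H^2$-solutions and extended by continuous dependence.

Fix a smooth convex function $\Phi$ with $\Phi(\zeta)=\zeta_+$ for $|\zeta|\ge1$, and fix $v\in\RR$. For $t\ge1$ and $b\in\RR$, let
\[
L=t^{4/5},\qquad d=t^{1/5},\qquad z=x_1-vt+Lb,\qquad \zeta=z/d,\qquad \varphi^b=d\,\Phi(\zeta),
\]
and
\[
G_b(t):=I[\varphi^b](t)-\tfrac12Lb^2 .
\]
With $\beta:=v-\dot Lb+\dot d\,\zeta$, identity \eqref{eq-vir} becomes
\begin{align}\label{eq-Gb}
\ddot G_b={}&\frac1d\int\Phi''\,|(-i\partial_1-\beta)u|^2
+\int\big[\ddot d\,(\Phi-\zeta\Phi')+\ddot L\,b\,\Phi'\big]\rho-\tfrac12\ddot L\,b^2\nonumber\\
&-\frac1{4d^3}\int\Phi''''\rho+\int\Phi'\rho\,\partial_1W[u],
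\end{align}
where $\Phi$ and its derivatives are evaluated at $\zeta$. The first term is nonnegative. The last term is the force across the plane $z=0$, and it need not be small if a lump sits on this plane.

\subsubsection*{Step 2: Choosing the Plane}

Let $G(t):=\max_{b\in\RR}G_b(t)$. Since $\partial_bG_b=L(\int\Phi'\rho-b)$, the maximum is attained, and every maximizer lies in $[0,N]$. In particular, $G$ is continuous.

\begin{lemma}\label{lem-plane}
If $b$ is a maximizer at time $t\ge1$, then $\ddot G_b(t)\ge-C_0t^{-11/10}$.
\end{lemma}

\begin{proof}
Write $\varphi(z)=d\,\Phi(z/d)$ and $n(r)=\int_{|z|\le r}\rho$. The inequality $G_{b+s/L}+G_{b-s/L}\le2G_b$ reads
\[
\int\big[\varphi(z+s)+\varphi(z-s)-2\varphi(z)\big]\rho\,dx\le s^2/L .
\]
The bracket is nonnegative by convexity. Let $r\ge d$ and $s=3r$. For $|z|\le r$ we have $\varphi(z)\le(z+r)/2$, so that the bracket is at least $2r$. Hence
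\begin{equation}\label{eq-slab}
n(r)\le5r/L\qquad\mbox{for }r\ge d .
\end{equation}
The term with $\Phi''''$ in \eqref{eq-Gb} is thus $O(d^{-2}L^{-1})=O(t^{-6/5})$. The terms with $\ddot d$ and $\ddot L$ are also $O(t^{-6/5})$.

After symmetrization, the force term is bounded by
\[
\iint\frac{|\Phi'(\zeta(x))-\Phi'(\zeta(y))|}{|x-y|^2}\,\rho(x)\rho(y)\,dx\,dy .
\]
The integrand vanishes unless $|z(x)|,|z(y)|\le d+|x-y|$. For $|x-y|\le d$, the numerator is $O(|x-y|/d)$. By \eqref{eq-Coul} and \eqref{eq-slab}, these pairs contribute at most
\[
Cd^{-1}n(2d)^{3/2}\|\nabla u\|_2\lesssim d^{1/2}L^{-3/2}=t^{-11/10}.
\]
The pairs with $r<|x-y|\le2r$, where $r=2^kd$ and $k\ge0$, contribute at most $r^{-2}n(3r)^2\lesssim\min(L^{-2},r^{-2})$. The sum over $k$ is $O(t^{-8/5}\log2t)$.
\end{proof}

\subsubsection*{Step 3: Conclusion}

By Lemma \ref{lem-plane}, the continuous function $G(t)-12C_0t^{9/10}$ is touched from below, at every $t>1$, by a $C^2$-function with positive second derivative at that point. Subtracting a linear function can therefore never produce an interior local maximum, and so this function is convex. As $|G(t)|\lesssim\langle v\rangle t$, we conclude that $G(t)/t$ has a finite limit.

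Moreover, $G(t)=I[(x_1-vt)_+](t)+O(t^{4/5})$. Taking the difference for two values $v<v'$, we see that
\begin{equation}\label{eq-marg}
\lim_{t\to\infty}\int\big[(y_1-v)_+-(y_1-v')_+\big]\,d\mu_t(y)\quad\mbox{exists.}
\end{equation}
The same holds for every other direction.

Finally, the continuity equation, tested with a cutoff at a fixed radius, gives
\[
\int_{|x|\ge2Rt}\rho(t)\le\int_{|x|\ge Rt}\rho(0)+C/R .
\]
So the family $(\mu_t)_{t\ge1}$ is tight. By \eqref{eq-marg}, any two of its limit points have the same one-dimensional marginals. They then have the same Fourier transform and are equal. This proves Theorem \ref{th-1}. \qed

\subsection{Proof of Theorem \ref{th-2} (Singular Continuous Distributions)}

We first construct an approximate solution $u_a=ae^{iS}$ from a flow. Given a smooth density $\rho_0>0$ and diffeomorphisms $q\mapsto X(t,q)$ of $\RR^3$, define $a>0$, $v$ and $\cF$ by
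\begin{equation}\label{eq-flow}
a(t,X)^2\det\nabla X=\rho_0,\qquad v(t,X)=\dot X,\qquad
\cF=\ddot X-\nabla_x\Big(W[a]+\frac{\Delta a}{2a}\Big)(t,X).
\end{equation}
Then $\partial_ta^2+\operatorname{div}(a^2v)=0$. If $v=\nabla S$, it follows that
\begin{equation}\label{eq-mad}
\cE:=i\partial_tu_a+\tfrac12\Delta u_a+W[u_a]u_a=-e\,u_a,\qquad
e:=\partial_tS+\tfrac12|\nabla S|^2-W[a]-\frac{\Delta a}{2a},
\end{equation}
and $\nabla e(t,X)=\cF$. Our aim in Steps 1--3 is a flow with $\cF=O(t^{-\infty})$.

\subsubsection*{Step 1: The Geometry}

Fix $N_1\in(N_0,N)$ and put $\rho_*=3N_1/4\pi$. Choose $\rho_0>0$ smooth and radial, equal to $\rho_*$ for $|q|\le1$, equal to a multiple of $e^{-|q|}$ for $|q|\ge2$, and with $\int\rho_0=N$. Choose $\theta_k\in(0,1)$ with $N_1\prod_{k\ge1}\theta_k=N_0$.

The closed unit ball is the \emph{core} of level $0$. In the interior of each core of level $k-1$ we choose finitely many disjoint closed balls $B=\overline{B}(c_B,r_B)$ with $r_B\le2^{-k}$. These are the \emph{holes} of level $k$. Each hole contains a concentric closed ball of radius $r_B'<r_B$, which is a core of level $k$. By Vitali's covering theorem, we can arrange that the new cores fill exactly the fraction $\theta_k$ of the old core. Let $K_k$ be the union of the $n_k$ cores of level $k$. Then $n_k\to\infty$, and
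\begin{equation}\label{eq-C}
\cC:=\bigcap_kK_k\qquad\mbox{satisfies}\qquad\int_\cC\rho_0=N_0 .
\end{equation}

Let $\delta_k$ be the minimum of $r_B'$ and $r_B-r_B'$ over the holes of level $k$. We choose expansion rates $1\ge h_0>h_1>\dots>0$ so small that
\begin{equation}\label{eq-hk}
h_k\le e^{-1/\delta_{k+1}}\qquad\mbox{and}\qquad h_k\le e^{-n_k}.
\end{equation}
Let $\vartheta$ be smooth and nondecreasing, with $\vartheta(s)=0$ for $s\le0$, $\vartheta(s)=e^{-1/s}$ for small $s>0$, and $\vartheta(s)=1$ for $s\ge1$. For a hole $B$ of level $k$, put
\[
h_B(q):=h_k+(h_{k-1}-h_k)\,\vartheta\Big(\frac{2(|q|-r_B')}{r_B-r_B'}\Big).
\]
We have $|\vartheta^{(l)}|\le C_{l,\eps}\vartheta^{1-\eps}$ for $0<\eps<1$, and $h_{k-1}\vartheta\le h_B$. Thus \eqref{eq-hk} gives, for $|\beta|\ge1$,
\begin{equation}\label{eq-flat}
|\partial^\beta h_B|\le C_{\beta,\eps}\,\delta_k^{-|\beta|}h_{k-1}^\eps\,h_B^{1-\eps}\le C'_{\beta,\eps}\,h_B^{1-\eps},
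\end{equation}
with constants that do not depend on $B$ or $k$.

\subsubsection*{Step 2: Radial Flows}

We consider a family of \emph{pieces}, each given by three radial functions $(\varrho,M,h)$ on $\RR^3$:
\begin{itemize}
\item the outer piece, with $\varrho=\rho_0$, $M(q)=|q|^{-3}\int_{|q'|<|q|}\rho_0$ and $h\equiv h_0$;
\item one piece for each hole $B$, with $\varrho\equiv\rho_*$, $M\equiv N_1$ and $h=h_B$.
\end{itemize}
In this step, \emph{all constants and all thresholds for $t$ are uniform over the pieces.}

Let $\Sigma^p$ be the class of families of smooth functions $f(t,q)$, indexed by the pieces and defined for large $t$, such that
\[
|(t\partial_t)^l\partial_q^\beta f|\le C_{l,\beta,\eps}\,t^{-p+\eps}\langle q\rangle^{-|\beta|}\qquad\mbox{for all }l,\ \beta\mbox{ and }\eps>0 .
\]
Put $\Sigma^\infty=\bigcap_p\Sigma^p$ and $r=|q|$. We have $\Sigma^p\Sigma^{p'}\subset\Sigma^{p+p'}$. If $f\in\Sigma^0$ is real and $e^f\lesssim t^{-p}$, then $e^f\in\Sigma^p$. On radial functions, the map $f\mapsto r^{-1}\partial_rf$ preserves $\Sigma^p$. Near the origin this follows from the formula $r^{-1}\partial_rf(q)=\int_0^1s^2(\Delta f)(sq)\,ds$.

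A radial flow has the form $X=\lambda(t,q)\,q$. The eigenvalues of $\nabla X$ are $\lambda,\lambda$ and $J:=\lambda+q\cdot\nabla\lambda$. By Newton's theorem, the gravitational force is $-M\lambda^{-2}q$. The flow without quantum pressure is therefore given by
\begin{equation}\label{eq-dust}
\dot\lambda_0=\sqrt{h^2+2M/\lambda_0},\qquad\lambda_0(1,q)=1,\qquad\mbox{so that}\quad\ddot\lambda_0=-M/\lambda_0^2 .
\end{equation}
We write $\Lambda_k(t)$ for the solution with $M=N_1$ and $h=h_k$, and $J_0=\lambda_0+q\cdot\nabla\lambda_0$. The next lemma is proved in Appendix \ref{app-dust}.

\begin{lemma}\label{lem-dust}
For $t\ge2$ the following hold.
\begin{enumerate}
\item[i)] $t^{2/3}\lesssim\lambda_0\lesssim t$ and $t\dot\lambda_0\approx\lambda_0$, and $\dot\lambda_0$ decreases to $h$ as $t\to\infty$.
\item[ii)] $\log\lambda_0\in\Sigma^0$ and $\log\dot\lambda_0\in\Sigma^0$.
\item[iii)] $J_0\gtrsim\lambda_0$ and $|\dot J_0|\lesssim J_0/t$.
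\end{enumerate}
\end{lemma}

In particular, $(J_0/\lambda_0)^{\pm1}$ and $(t\dot\lambda_0/\lambda_0)^{\pm1}$ belong to $\Sigma^0$, while $\lambda_0^{-1}\in\Sigma^{2/3}$.

Now let $\lambda=\lambda_0(1+f)$ with a radial $f\in\Sigma^{2/3}$. Then $J/J_0-1\in\Sigma^{2/3}$. So for large $t$,
\begin{equation}\label{eq-sharp}
\lambda,\,J\gtrsim\lambda_0\gtrsim t^{2/3},\qquad|\dot\lambda|/\lambda+|\dot J|/J\lesssim1/t,\qquad|\dot\lambda|\lesssim1 .
\end{equation}
The matrix $(\nabla X)^{-1}=\lambda^{-1}(1-J^{-1}q\otimes\nabla\lambda)$ has entries in $\lambda_0^{-1}\Sigma^0$. Hence every derivative in the variable $x=X(t,q)$ gains a factor $\lambda_0^{-1}$.

The amplitude is $a=(\varrho/\lambda^2J)^{1/2}$, and $\nabla_q\log a\in\Sigma^0$. It follows that $\Delta_xa/2a\in\lambda_0^{-2}\Sigma^0$, and that
\[
\nabla_x\frac{\Delta_xa}{2a}=\cQ[\lambda]\,q,\qquad\mbox{where}\quad
\cQ[\lambda]:=\frac1{rJ}\,\partial_r\Big(\frac{\Delta_xa}{2a}\Big)\in\lambda_0^{-3}\Sigma^0 .
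\]
The function $\lambda_0^3\cQ[\lambda]$ is built from $f$ and fixed elements of $\Sigma^0$ by sums, products, the operators $\nabla$, $q\cdot\nabla$, $r^{-1}\partial_r$, and divisions by $1+f$ and $J/J_0$. So if $f$ is changed by an element of $\Sigma^p$, $p\ge2/3$, then $\cQ[\lambda]$ changes by an element of $\lambda_0^{-3}\Sigma^p$. Define the residual
\[
\cR[\lambda]:=\frac{t^2}{\lambda_0}\Big(\ddot\lambda+\frac M{\lambda^2}-\cQ[\lambda]\Big).
\]

\begin{lemma}\label{lem-wkb}
There is a radial $f\in\Sigma^{2/3}$ such that $\lambda=\lambda_0(1+f)$ satisfies $\cR[\lambda]\in\Sigma^\infty$. Moreover, $f$ and $\cR[\lambda]$ vanish on every open radial set on which $\varrho$, $M$ and $h$ are constant.
\end{lemma}

\begin{proof}
Since $t^2\lambda_0^{-4}\in\Sigma^{2/3}$, we have $\cR[\lambda_0]\in\Sigma^{2/3}$. Suppose that $\lambda/\lambda_0-1\in\Sigma^{2/3}$ and $\cR=\cR[\lambda]\in\Sigma^p$, where $p\ge2/3$ is a multiple of $2/3$. We solve
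\begin{equation}\label{eq-lin}
\ddot\eta-\frac{2M}{\lambda_0^3}\,\eta=\frac1{\dot\lambda_0}\,\partial_t\Big(\dot\lambda_0^2\,\partial_t\frac{\eta}{\dot\lambda_0}\Big)=-\frac{\lambda_0}{t^2}\,\cR
\end{equation}
by putting
\[
\gamma(t)=\int_t^\infty\Big(\frac{\dot\lambda_0(s)}{\dot\lambda_0(t)}\Big)^2\frac{\lambda_0(s)}{s\dot\lambda_0(s)}\,\cR(s)\,\frac{ds}s,
\qquad\eta(t)=\dot\lambda_0(t)\int^t\gamma(s)\,ds .
\]
The last integral starts at a fixed large time if $p<1$, and at $+\infty$ if $p>1$.

The squared ratio in the first integral is at most $1$, and its logarithmic derivatives are controlled by Lemma \ref{lem-dust} ii). Thus $\gamma\in\Sigma^p$, $\int^t\gamma\in\Sigma^{p-1}$ and $\eta\in\lambda_0\Sigma^p$. By \eqref{eq-lin},
\[
\cR[\lambda+\eta]=\frac{t^2M}{\lambda_0}\Big(\frac1{(\lambda+\eta)^2}-\frac1{\lambda^2}+\frac{2\eta}{\lambda_0^3}\Big)-\frac{t^2}{\lambda_0}\big(\cQ[\lambda+\eta]-\cQ[\lambda]\big).
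\]
Both terms lie in $\Sigma^{p+2/3}$, because $t^2\lambda_0^{-3}\in\Sigma^0$ and $t^2\lambda_0^{-4}\in\Sigma^{2/3}$.

Iterating, we obtain corrections $\eta_n=\lambda_0f_n$ with $f_n\in\Sigma^{2n/3}$. Let $f=\sum_{n\ge1}\vartheta(t/\tau_n-1)f_n$, where $\tau_n\to\infty$ so fast that $f-\sum_{n\le l}f_n\in\Sigma^{2(l+1)/3}$ for all $l$ (Borel summation). The residuals of $f$ and of the $l$-th partial sum differ by an element of $\Sigma^{2(l+1)/3}$. Hence $\cR[\lambda]\in\Sigma^\infty$.

Where $\varrho,M,h$ are constant, $\lambda_0$ is independent of $q$ and $\cQ[\lambda_0]=0$. The solution of \eqref{eq-lin} is computed separately for each $q$, and $\cQ$ is local. By induction, all corrections and residuals vanish there.
\end{proof}

We denote the resulting functions by $\lambda_{\rm out}$ and $\lambda_B$. They are defined for $t\ge T_0$, with a common $T_0$. We have $\lambda_{\rm out}=\Lambda_0$ for $|q|\le1$. For a hole of level $k$, we have $\lambda_B=\Lambda_k$ for $|q|\le r_B'$, and $\lambda_B=\Lambda_{k-1}$ for $|q|\ge(r_B+r_B')/2$.

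\subsubsection*{Step 3: Nesting the Flows}

Let $X_0=\lambda_{\rm out}(t,q)\,q$. For $k\ge1$, let $X_k=X_{k-1}$ outside the holes of level $k$, and
\[
X_k(t,q):=X_{k-1}(t,c_B)+\lambda_B(t,q-c_B)\,(q-c_B)\qquad\mbox{on each hole $B$ of level $k$.}
\]
By induction, $\nabla X_k$ equals $\Lambda_k$ times the identity on the cores of level $k$. So $X_k$ agrees with $X_{k-1}$ near $\partial B$, and both map $B$ onto the same ball. Thus $X_k(t,\cdot)$ is a smooth diffeomorphism of $\RR^3$. Let $a_k$ and $\cF_k$ be associated with $X_k$ and $\rho_0$ by \eqref{eq-flow}, and put $W_k=W[a_k]$.

We claim that on each core of level $k$ we have $\cF_k=0$, and that $\nabla^2W_k$ equals $-N_1\Lambda_k^{-3}$ times the identity on its image. For $k=0$ this follows from Newton's theorem and Lemma \ref{lem-wkb}. Assume it for $k-1$.

The function $a_k^2-a_{k-1}^2$ is supported in the images of the holes of level $k$. On each of these balls it is radial about the center and has integral zero. By Newton's theorem, $\nabla W_k=\nabla W_{k-1}$ outside these balls, so that $\cF_k=\cF_{k-1}$ outside the holes. For $q\in B$, the same theorem and the induction hypothesis give
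\[
\nabla W_k(X_k(q))=\nabla W_{k-1}(X_{k-1}(c_B))-N_1\lambda_B^{-2}\,(q-c_B).
\]
Since $a_{k-1}$ is constant near $X_{k-1}(c_B)$ and $\cF_{k-1}(c_B)=0$, we obtain
\[
\cF_k(t,q)=t^{-2}\big(\lambda_0\,\cR[\lambda_B]\big)(t,q-c_B)\,(q-c_B)\qquad\mbox{on }B,
\]
where $\lambda_0$ belongs to the piece $B$. This vanishes on the core, and the claim follows.

Thus, near every point, $X_k$ is a translate of one of the radial flows of Step 2, and $\cF_k$ is the corresponding residual. The estimates of Step 2 therefore hold for $X_k$, uniformly in $k$. The matrices $\nabla X_k$ and $\nabla\dot X_k$ are symmetric and commute, and $\nabla X_k\gtrsim t^{2/3}$. Moreover, $X_k=X_0$ for $|q|\ge1$, and \eqref{eq-sharp} gives
\begin{equation}\label{eq-cauchy}
t^{-1}|X_k-X_{k-1}|+|\dot X_k-\dot X_{k-1}|\lesssim2^{-k}.
\end{equation}
Hence $X_k$ converges, locally uniformly with all derivatives, to a smooth family of diffeomorphisms $X$.

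Let $a,v,\cF$ be associated with $X$. The densities $a_k^2$ converge uniformly and coincide outside a ball, so $\cF_k\to\cF$, and all pointwise bounds pass to the limit. The matrix $\nabla v=\nabla\dot X(\nabla X)^{-1}$ is symmetric, so $v=\nabla S$. We fix $S(t,0)$ by requiring $e(t,0)=0$ in \eqref{eq-mad}.

At $x=X(t,q)$, we then have for all $\beta$ and $K$
\begin{equation}\label{eq-euler}
\begin{gathered}
a\lesssim t^{-1}\sqrt{\rho_0(q)},\qquad|x|/t+|v|\lesssim\langle q\rangle,\qquad
|\partial_x^\beta\nabla v|\lesssim t^{-1-|\beta|/2},\\
|\partial_x^\beta\nabla\log a|\lesssim t^{-(1+|\beta|)/2},\qquad|\partial_x^\beta\nabla e|\lesssim t^{-K}\langle q\rangle .
\end{gathered}
\end{equation}
Here the bounds for $a$ and $\nabla v$ come from \eqref{eq-sharp}, without any loss $t^\eps$. Each further derivative gains $t^{-2/3+\eps}\le t^{-1/2}$. Also $\langle q\rangle\lesssim\langle x\rangle$, so that $|e|\lesssim t^{-K}\langle x\rangle^2$. As $\rho_0$ has all moments, $u_a=ae^{iS}$ satisfies, for all $l$ and $\beta$,
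\begin{gather}
t\|a\|_\infty+t^{3/2}\|\nabla a\|_\infty+t\|\nabla^2S\|_\infty+t^{3/2}\|\nabla^3S\|_\infty\lesssim1,\label{eq-H1}\\
\|\langle x/t\rangle^l\partial^\beta u_a\|_2\lesssim1,\qquad\cE=O(t^{-\infty})\ \mbox{ in }\cS.\label{eq-H2}
\end{gather}

\subsubsection*{Step 4: The Linear Response}

Let $U(s,t)$ be the unitary propagator of $H(t)=-\frac12\Delta-W[u_a(t)]$. The following estimate controls how the density reacts to a perturbation of the potential. Taking the imaginary part is essential, since the inner product itself can be as large as $t^{-2/3}$.

\begin{lemma}\label{lem-resp}
There is a constant $C_*$ such that, for $T_0\le t\le s$ and all real $\phi,\psi\in\dot H^1(\RR^3)$,
\[
\big|\im\big\langle U(s,t)\,\phi u_a(t),\,\psi u_a(s)\big\rangle\big|\le\frac{C_*}t\Big(\frac st\Big)^{C_*}\|\nabla\phi\|_2\|\nabla\psi\|_2 .
\]
\end{lemma}

\begin{proof}
By density, we may assume $\phi,\psi\in\cS$ and $\|\nabla\phi\|_2=\|\nabla\psi\|_2=1$. In this proof, $\preceq$ denotes an inequality up to a factor $C(s/t)^C$. Split $\phi=\phi^\flat+\phi^\sharp$ by a smooth radial cutoff at frequency $t^{-1/2}$, so that
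\[
\|\nabla\phi^\flat\|_2+t^{1/2}\|\nabla^2\phi^\flat\|_2+t^{-1/2}\|\phi^\sharp\|_2\lesssim1 .
\]
Split $\psi$ in the same way. For $\tau\in[t,s]$, let $\phi_\tau$ and $\psi_\tau$ be the real solutions of $(\partial_\tau+\nabla S\cdot\nabla)g=0$ with $\phi_t=\phi^\flat$ and $\psi_s=\psi^\flat$. Differentiating this equation and using \eqref{eq-H1}, we find
\[
\|\nabla\phi_\tau\|_2+t^{1/2}\|\nabla^2\phi_\tau\|_2\preceq1,
\]
and likewise for $\psi_\tau$. A direct computation gives
\begin{equation}\label{eq-Cphi}
A_\phi(\tau):=(\partial_\tau+iH)(\phi_\tau u_a)=-ie^{iS}\big(\nabla\phi_\tau\cdot\nabla a+\tfrac12a\Delta\phi_\tau\big)-i\phi_\tau\cE .
\end{equation}
We bound the last term by $\|\phi_\tau\|_6\|\cE\|_3$. Then \eqref{eq-H1} shows that $\|A_\phi\|_2\preceq t^{-3/2}$, and the same holds for $A_\psi$.

Put $\Psi(\tau)=U(\tau,s)\,\psi u_a(s)$. By Duhamel's formula,
\[
\Psi(\tau)=\psi_\tau u_a(\tau)+R(\tau),\qquad
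\|R(\tau)\|_2\le\|\psi^\sharp u_a(s)\|_2+\int_t^s\|A_\psi\|_2\preceq t^{-1/2}.
\]
We have to estimate $\im\langle\phi u_a(t),\Psi(t)\rangle$. Since $\phi^\sharp$ and $\psi_t$ are real,
\[
|\im\langle\phi^\sharp u_a(t),\Psi(t)\rangle|=|\im\langle\phi^\sharp u_a(t),R(t)\rangle|\preceq t^{-1/2}\cdot t^{-1/2}.
\]

For the part $\phi^\flat$, consider $m(\tau)=\im\langle\phi_\tau u_a(\tau),\Psi(\tau)\rangle$. We have $m(s)=0$ and
\[
m'(\tau)=\im\langle A_\phi,\psi_\tau u_a\rangle+\im\langle A_\phi,R\rangle .
\]
The second term is $\preceq t^{-2}$. For the first, \eqref{eq-Cphi} and an integration by parts yield
\[
\langle A_\phi,\psi_\tau u_a\rangle=-\frac i2\int a^2\,\nabla\phi_\tau\cdot\nabla\psi_\tau\,dx+i\langle\phi_\tau\cE,\psi_\tau u_a\rangle,
\]
which is also $\preceq t^{-2}$ in modulus. Hence $|m(t)|\preceq t^{-1}$.
\end{proof}

\subsubsection*{Step 5: The Exact Solution}

\begin{lemma}\label{lem-shadow}
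There is a Schwartz solution $u$ of \eqref{eq-H} with $u-u_a=O(t^{-\infty})$ in $\cS$.
\end{lemma}

\begin{proof}
For large $n$, let $u_n$ be the solution with $u_n(n)=u_a(n)$, and put $w=u_n-u_a$. All constants below are independent of $n$. We have
\[
i\partial_tw=Hw-\psi u_a-\cN,\qquad\psi:=|x|^{-1}\ast2\re(\bar u_aw),\qquad\cN:=\psi w+W[w]u_n+\cE,
\]
and hence
\begin{equation}\label{eq-duh}
w(t)=-i\int_t^nU(t,s)\,(\psi u_a+\cN)(s)\,ds .
\end{equation}

Let $K\ge K_0:=\max(4,2C_*+1)$. Suppose that, on an interval $[t_*,n]$ with $t_*\ge T_0$,
\begin{equation}\label{eq-boot}
\|w(t)\|_{H^1}\le\min(1,At^{-K}).
\end{equation}
By \eqref{eq-Coul} and \eqref{eq-H2}, we then have $\|\cN\|_2\lesssim t^{-2K}$. Let $y(t)=\|\nabla\psi(t)\|_2$. As $-\Delta\psi=8\pi\re(\bar u_aw)$, formula \eqref{eq-duh} gives
\[
y(t)^2=8\pi\re\langle\psi u_a,w\rangle(t)=8\pi\int_t^n\im\big\langle U(s,t)(\psi u_a)(t),(\psi u_a+\cN)(s)\big\rangle\,ds .
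\]
We apply Lemma \ref{lem-resp} and the bound $\|\psi u_a\|_2\le\|\psi\|_6\|u_a\|_3\lesssim y$. This yields
\[
y(t)\le8\pi C_*\int_t^n\Big(\frac st\Big)^{C_*}y(s)\,\frac{ds}t+Ct^{1-2K}.
\]
On functions with the norm $\sup t^{2K-1}|y(t)|$, the integral operator on the right has norm at most $8\pi C_*/(2K-2-C_*)$. We increase $K_0$ so that this is at most $1/2$. Then $y\lesssim t^{1-2K}$, and \eqref{eq-duh} gives $\|w\|_2\lesssim t^{2-2K}$. By \eqref{eq-Hk} below, with $k=1$, we conclude that \eqref{eq-boot} implies
\begin{equation}\label{eq-improve}
\|w(t)\|_{H^1}\le C(A,K)\,t^{3-2K}\qquad\mbox{on }[t_*,n].
\end{equation}

Take $A=1$ and $K=K_0$, and choose $T\ge T_0$ with $C(1,K_0)T^{3-K_0}\le1/2$. Since $w(n)=0$, a continuity argument proves \eqref{eq-boot} on $[T,n]$. Repeated use of \eqref{eq-improve} then shows that $\|w\|_{H^1}=O(t^{-\infty})$ on $[T,n]$, uniformly in $n$. By Appendix \ref{app-high}, the same holds for every Schwartz seminorm.

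A subsequence of $u_n(T)$ therefore converges in $\cS$. Let $u$ be the solution with the limit as datum at time $T$. By continuous dependence, $u_n(t)\to u(t)$ in $H^1$ for each $t$ along this subsequence, and the bounds pass to the limit.
\end{proof}

\subsubsection*{Step 6: Conclusion}

The solution $u$ has mass $\int\rho_0=N$, and i) follows from \eqref{eq-H1}.

For each piece, $\dot\lambda$ and $\lambda/t$ tend to $h$. Hence $\dot X_k$ and $X_k/t$ converge pointwise to the map $V_k$ defined as follows: $V_0(q)=h_0q$,
\[
V_k(q)=V_{k-1}(c_B)+h_B(q-c_B)\,(q-c_B)\qquad\mbox{on each hole $B$ of level $k$,}
\]
and $V_k=V_{k-1}$ elsewhere. By \eqref{eq-cauchy}, the $V_k$ converge uniformly to a continuous map $V$, and
\begin{equation}\label{eq-V}
\dot X(t,q)\to V(q),\qquad X(t,q)/t\to V(q)\qquad\mbox{as }t\to\infty .
\end{equation}
Since $\int g(x/t)\,a^2dx=\int g(X/t)\,\rho_0\,dq$, the limit $\mu$ is the image of $\rho_0\,dq$ under $V$.

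Each $V_k$ is a diffeomorphism, because $h_B$ is positive and radially nondecreasing. It maps each hole of level $k$ onto the same ball as $V_{k-1}$ does. Consequently, $V=V_k$ outside $K_k$, and $V$ maps each core of level $k$ into its image under $V_k$. That image is a ball of radius at most $h_k$.

It follows that $V$ is injective. Indeed, given two distinct points, choose $k$ so large that each of them lies in $\cC$ or outside $K_k$, and that no core of level $k$ contains both. Their images under $V$ then lie in disjoint sets, since $V_k$ is injective. Thus $\mu$ has no atoms.

The compact set $Z=V(\cC)$ has $\mu(Z)=N_0$ by \eqref{eq-C}. For every $k$, it is covered by $n_k$ balls of radius $h_k\le e^{-n_k}$, so it has Hausdorff dimension zero. The complement of $\cC$ is the union of the sets $\RR^3\setminus K_k$, on each of which $V$ coincides with a diffeomorphism. So $\mu$ is absolutely continuous outside $Z$. This proves ii).

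For iii), we use \eqref{eq-euler} to obtain
\[
\|u_a(\cdot+y)-e^{iy\cdot\nabla S}u_a\|_2\le|y|\,\|\nabla a\|_2+|y|^2\|\nabla^2S\|_\infty\|a\|_2\lesssim\langle y\rangle^2t^{-1/2}.
\]
Integration against $\hat\chi(y)$ shows that $\|\chi(D)u_a-\chi(\nabla S)u_a\|_2\to0$. Finally,
\[
\|(\chi(\nabla S)-\chi(x/t))u_a\|_2^2=\int|\chi(\dot X)-\chi(X/t)|^2\rho_0\,dq\to0
\]
by \eqref{eq-V}. This proves Theorem \ref{th-2}. \qed

\subsection{Proof of Theorem \ref{th-3} (Failure of Weak Soliton Resolution)}

Let $g$ be the profile of $f$, and let $\eps>0$. As $Z$ is a compact null set, there is $\chi\in C_0^\infty$ with $0\le\chi\le1$, $\chi=1$ on $Z$ and $\|\chi\hat g\|_2\le\eps$. Put $F(t)=\chi(x/t)u(t)$. Then
\[
\lim\langle F,u\rangle=\int\chi\,d\mu\ \ge\ \int\chi^2d\mu=\lim\|F\|_2^2\ \ge\ N_0 .
\]

Next, $\limsup|\langle F,f\rangle|\le\eps\sqrt N$. For the first form of $f$ this follows from Theorem \ref{th-2} iii). For the second form it follows from the standard limit $\|\chi(x/t)e^{it\Delta/2}g\|_2\to\|\chi\hat g\|_2$.

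Since $\mu_t\to\mu$ narrowly and $\mu$ has no atoms, the $\mu_t$-measure of a ball of radius $R(t)/t$ tends to zero, uniformly in its center. So the $L^2$-norm of $F$ outside $\Omega(t)$ tends to zero. By the Cauchy--Schwarz inequality,
\[
\liminf_{t\to\infty}\|u-f\|_{L^2(\Omega(t))}\ge\liminf_{t\to\infty}\frac{|\langle F,u-f\rangle|}{\|F\|_2}\ge\sqrt{N_0}-\eps\sqrt{N/N_0}.
\]
Letting $\eps\to0$ finishes the proof. \qed

\appendix
\section{Appendix}\label{sec-app}

\subsection{Proof of Lemma \ref{lem-dust}}\label{app-dust}

Put $P(\lambda,q)=h^2+2M/\lambda$. For $\lambda\ge1$ we have $\lambda^{-1}\lesssim P\lesssim1$. The lower bound follows from $M=N_1$ for the holes, and from $h=h_0$ for the outer piece.

i) These bounds and $\dot\lambda_0^2=P$ give $t^{2/3}\lesssim\lambda_0\lesssim t$. Thus $\dot\lambda_0$ decreases to $h$. Concavity gives $\lambda_0\ge1+(t-1)\dot\lambda_0\gtrsim t\dot\lambda_0$. On the other hand, $\lambda_0^{1/2}\dot\lambda_0$ is increasing, so that $\lambda_0^{3/2}-1\le\frac32t\lambda_0^{1/2}\dot\lambda_0$. Together with $\lambda_0^{-1/2}\lesssim\dot\lambda_0$, this gives $\lambda_0\lesssim t\dot\lambda_0$. All of this holds for $t\ge1$.

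ii) For $\lambda\ge1$ and every $\eps>0$, we claim that
\begin{equation}\label{eq-P}
|(\lambda\partial_\lambda)^l\partial_q^\beta P|\lesssim\lambda^\eps\langle q\rangle^{-|\beta|}P .
\end{equation}
For the outer piece this is clear, since $P\approx1$ and $|\partial^\beta M|\lesssim\langle q\rangle^{-3-|\beta|}$. For a hole, the $q$-derivatives are supported in $|q|\le1$, and \eqref{eq-flat} gives $|\partial^\beta(h^2)|\lesssim P^{1-\eps}\lesssim\lambda^\eps P$. By the chain rule, \eqref{eq-P} also holds with $P^{-1/2}$ in place of $P$.

The function $t\mapsto\lambda_0$ is the inverse of
\[
\mathcal T(\lambda,q)=1+\int_1^\lambda P(\sigma,q)^{-1/2}\,d\sigma .
\]
By i), $\lambda\partial_\lambda\mathcal T=\lambda P^{-1/2}\approx\mathcal T$. Hence \eqref{eq-P} holds for $\mathcal T$ as well, and $\lambda\partial_\lambda\log\mathcal T\approx1$. Differentiating the identity $\log\mathcal T(\lambda_0,q)=\log t$ repeatedly, and using $\lambda_0\lesssim t$, we get $\log\lambda_0\in\Sigma^0$. Then $\log\dot\lambda_0=\frac12\log P(\lambda_0,q)\in\Sigma^0$ by \eqref{eq-P}.

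iii) The radius $R=r\lambda_0$ satisfies $\dot R^2=r^2h^2+2r^3M/R$ and $\partial_rR=J_0$. We differentiate in $r$ and use $\partial_r(r^3M)=4\pi r^2\varrho$ and $\ddot R=-r^3M/R^2$. The result is
\[
\partial_t\Big(\frac{J_0}{\dot\lambda_0}\Big)=\Gamma:=\frac{h^2+rh\,\partial_rh+4\pi\varrho/\lambda_0}{\dot\lambda_0^2},\qquad J_0(1,q)=1 .
\]
For a hole, $\Gamma\ge1$, because $\partial_rh\ge0$ and $4\pi\varrho=3M$. For the outer piece, $\Gamma\gtrsim h_0^2$. By i), $\lambda_0$ and $\dot\lambda_0$ vary only by bounded factors on $[t/2,t]$, and so does $\Gamma$. For $t\ge2$ we therefore have
\[
J_0\gtrsim t\dot\lambda_0\,\Gamma\gtrsim\lambda_0 .
\]
Finally, $\dot J_0=J_0\ddot\lambda_0/\dot\lambda_0+\dot\lambda_0\Gamma$ and $|\ddot\lambda_0|\le\dot\lambda_0^2/2\lambda_0$. Both terms are $O(J_0/t)$. \qed

\subsection{Higher Norms}\label{app-high}

In the setting of Lemma \ref{lem-shadow}, put $Y=W[u_n]-W[u_a]=|x|^{-1}\ast\re\big(\bar w(u_n+u_a)\big)$. Then
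\begin{equation}\label{eq-w2}
i\partial_tw=\big(-\tfrac12\Delta-W[u_n]\big)w-Yu_a-\cE,\qquad w(n)=0 .
\end{equation}
Let $k\ge1$, and assume that $u_n$ is bounded in $H^{\max(k-1,1)}$ on $[t,n]$. We claim that
\begin{equation}\label{eq-Hk}
\|\nabla^kw(t)\|_2\lesssim\int_t^n\big(\|w(s)\|_{H^{k-1}}+\|\cE(s)\|_{H^k}\big)\,ds .
\end{equation}

By \eqref{eq-Coul} and the Leibniz rule, we have $\|\nabla W[u_n]\|_\infty\lesssim1$ and $\|Y\|_\infty\lesssim\|w\|_2$. For $1\le|\beta|\le k$ we also have
\[
\|\partial^\beta W[u_n]\|_3\lesssim1,\qquad\|\partial^\beta Y\|_3\lesssim\|w\|_{H^{k-1}}.
\]
Apply $\partial^\alpha$ with $|\alpha|=k$ to \eqref{eq-w2}. The commutator terms $\partial^\beta W[u_n]\,\partial^{\alpha-\beta}w$ are estimated in $L^\infty\times L^2$ if $|\beta|=1$, and in $L^3\times L^6$ if $|\beta|\ge2$. These terms and $\partial^\alpha(Yu_a)$ are thus $O(\|w\|_{H^{k-1}})$ in $L^2$. The $L^2$ energy estimate gives \eqref{eq-Hk}.

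Once $\|w\|_{H^1}=O(t^{-\infty})$ is known, induction on $k$ shows that $\|w\|_{H^k}=O(t^{-\infty})$ for all $k$. Then all derivatives of $W[u_n]$ are bounded, and $\|\partial^\beta Y\|_\infty\lesssim\|w\|_{H^{|\beta|}}$ by \eqref{eq-Coul}.

For the weighted norms, let
\[
E_{l,k}=\sum_{|\gamma|\le l,\ |\alpha|\le k}\|x^\gamma\partial^\alpha w\|_2,\qquad E_{l,-1}=0 .
\]
Applying $x^\gamma\partial^\alpha$ to \eqref{eq-w2} and using \eqref{eq-H2}, we obtain for $l\ge1$
\[
E_{l,k}(t)\lesssim\int_t^n\big(E_{l-1,k+1}+E_{l,k-1}+s^lE_{0,k}\big)\,ds+O(t^{-\infty}).
\]
Induction on $l$, and for each $l$ on $k$, shows that $E_{l,k}=O(t^{-\infty})$, uniformly in $n$.

\begin{thebibliography}{KMR}

\bibitem[C]{C} T. Cazenave, \emph{Semilinear Schr\"odinger Equations}, Courant Lecture Notes 10, AMS, 2003.

\bibitem[D]{D} J. Derezi\'nski, \emph{Asymptotic completeness of long-range $N$-body quantum systems}, Ann. of Math. 138 (1993), 427--476.

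\bibitem[ES]{ES} A. Einstein and E. G. Straus, \emph{The influence of the expansion of space on the gravitation fields surrounding the individual stars}, Rev. Mod. Phys. 17 (1945), 120--124.

\bibitem[GV]{GV} J. Ginibre and G. Velo, \emph{On a class of non linear Schr\"odinger equations with non local interaction}, Math. Z. 170 (1980), 109--136.

\bibitem[G]{G} G. M. Graf, \emph{Asymptotic completeness for $N$-body short-range quantum systems: a new proof}, Comm. Math. Phys. 132 (1990), 73--101.

\bibitem[HJW]{HJW} A. Hassell, Q. Jia and X. Wu, \emph{Scattering in spacetime cones for the nonlinear Schr\"odinger equation}, arXiv:2610.29265.

\bibitem[HN]{HN} N. Hayashi and P. I. Naumkin, \emph{Asymptotics for large time of solutions to the nonlinear Schr\"odinger and Hartree equations}, Amer. J. Math. 120 (1998), 369--389.

\bibitem[KMR]{KMR} J. Krieger, Y. Martel and P. Rapha\"el, \emph{Two-soliton solutions to the three-dimensional gravitational Hartree equation}, Comm. Pure Appl. Math. 62 (2009), 1501--1550.

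\bibitem[L]{L} E. Lenzmann, \emph{Well-posedness for semi-relativistic Hartree equations of critical type}, Math. Phys. Anal. Geom. 10 (2007), 43--64.

\bibitem[LS]{LS} B. Liu and A. Soffer, \emph{The large time asymptotics of nonlinear multichannel Schr\"odinger equations}, arXiv:2501.07732.

\bibitem[Ma]{Ma} S. Masaki, \emph{Large time WKB approximation for multi-dimensional semiclassical Schr\"odinger--Poisson system}, arXiv:0906.2296.

\bibitem[Me]{Me} F. Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. 129 (1990), 223--240.

\bibitem[PX]{PX} B. Pausader and M. Xie, \emph{A physical-space approach to modified scattering for the 3D Hartree equation: full-space and Robin half-space}, arXiv:2610.21002.

\bibitem[Pe]{Pe} D. B. Pearson, \emph{Singular continuous measures in scattering theory}, Comm. Math. Phys. 60 (1978), 13--36.

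\bibitem[P]{P} F. Pusateri, \emph{Modified scattering for the boson star equation}, Comm. Math. Phys. 332 (2014), 1203--1234.

\bibitem[T]{T} T. Tao, \emph{A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations}, Dyn. Partial Differ. Equ. 4 (2007), 1--53.

\bibitem[W]{W} Y. Wu, \emph{Existence of multisoliton solutions of the gravitational Hartree equation in three dimensions}, arXiv:2407.18686.

\end{thebibliography}

\end{document}
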